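\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{qn}[subsubsection]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\m}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The direct summand theorem for integral extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a regular ring essentially of finite type over $\Z$, or over a complete local ring, is a direct summand of every integral extension, finite or not. Over $\Z$, the main step is to determine, up to an integer factor, which differential forms lift to the absolute integral closure. This also describes multiplier ideals in terms of linear forms on that closure, decides when the closure is a free module, and gives a local-global principle for projective schemes.
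\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

\subsection{} Hochster's direct summand conjecture states that every finite extension $R\subset T$ of a regular ring has an $R$-linear retraction. Hochster proved it for rings containing a field \cite{Ho1}, and Heitmann in dimension three \cite{He}. Andr\'e deduced the general case \cite{A2} from his perfectoid Abhyankar lemma \cite{A1}; see also \cite{B1}.

That lemma treats the covers with a given discriminant. Later work treats all covers of a domain $S$ together, through the integral closure $S^+$ of $S$ in an algebraic closure of its fraction field. Bhatt proved that $S^+/p$ is Cohen--Macaulay when $S$ is excellent \cite{B2}, and there is now a theory of test ideals in mixed characteristic \cite{MS,BM1,BM2}.

\subsection{} One would like a single retraction that works for all covers, that is, a retraction of $R\subset R^+$. Andr\'e's theorem says that this inclusion is \emph{pure}. Purity gives a retraction when $R$ is complete local, by Matlis duality, and normalized traces give one when $R\supset\Q$.

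In general there is none: Datta and Murayama found excellent regular domains of characteristic $p$ with $\Hom_R(R^{1/p},R)=0$ \cite{DM1}. In \cite{DM2} they ask when $R^+$ is \emph{solid}, meaning that $\Hom_R(R^+,R)\ne0$. They leave this open even for polynomial rings over a field of characteristic $p$. Over $\Z$ there is a further difficulty, since perfectoid methods work at one prime and produce linear forms with values in a completion.

\subsection{} Our main result settles the question for the rings of algebraic and arithmetic geometry.

\begin{thm}\label{T1}
Let $S$ be a domain essentially of finite type over $\Z$ or over a complete Noetherian local ring.
\begin{enumerate}
\item For every prime $Q$ such that $S_Q$ is regular, there is an $S$-linear map $\phi:S^+\to S$ with $\phi(1)\notin Q$. In particular $S^+$ is solid.
\item If $S$ is regular, then every injective integral homomorphism $S\to T$ has an $S$-linear retraction.
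\end{enumerate}
\end{thm}

Part (2) extends to regular rings that are not domains, one factor at a time. It implies, for instance, that an infinite system of linear equations over $\Z[x_1,\dots,x_n]$ has a solution in polynomials as soon as it has one in some integral extension.

\subsection{} Over $\Z$, the linear forms on $S^+$ detect the singularities of the generic fibre $S_\Q=S\otimes\Q$. This is in contrast with the forms on $S_\Q^+$, because every normal $\Q$-algebra is a direct summand of its integral extensions. Let $\omega_S$ denote the canonical module.

\begin{thm}\label{T2}
Let $S$ be a normal domain, finitely generated and flat over $\Z$.
\begin{enumerate}
\item The values $\phi(1)$, for $\phi\in\Hom_S(S^+,\omega_S)$, span over $\Q$ the module of top-degree forms that are regular on a resolution of $\Spec S_\Q$.
\item If $S$ is $\Q$-Gorenstein, the values $\phi(1)$, for $\phi\in\Hom_S(S^+,S)$, span over $\Q$ the multiplier ideal of $S_\Q$.
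\item If $S$ is regular, the $S$-module $S^+$ is free when $\dim S\le2$, and is not projective when $\dim S\ge3$.
\end{enumerate}
\end{thm}

On a projective scheme over $\Z$ we obtain a statement without denominators (Theorem \ref{T4}). For $L$ ample, a section of $\omega\otimes L$ that is a trace from each finite cover comes from a compatible system of sections on all of them.

\subsection{} A linear map $S^+\to\omega_S$ is an element of the inverse limit of the modules $\omega_{S'}$, where $S'$ runs over the finite extensions of $S$ and the transition maps are traces. This system need not satisfy the Mittag-Leffler condition, even for $S=\Z[x,y]$. We construct a subsystem with surjective transition maps.

At each prime $p$, the test modules of Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{BM2} provide such a subsystem, and its generic fibre does not depend on $p$. For a fixed $S'$ and almost all $p$, we identify the test module integrally, by restricting it to the fibre at $p$. The subsystems at the different primes can then be glued.

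\subsection{} The closest earlier results are those of \cite{BM2}, which include a description of multiplier ideals as \emph{intersections} of traces over a discrete valuation ring, and Smith's computation of the image of $\Hom(R^+,R)\to R$ for complete and graded Gorenstein rings of characteristic $p$ \cite[Appendix]{DM2}. What we add is the existence of compatible systems, without completion and at all primes at once.

This is a smaller step than the Abhyankar lemma itself. The deep inputs are quoted (Theorems \ref{CM}, \ref{BM} and \ref{Hara}), and the proofs below contain no new perfectoid construction. The questions that remain open are collected in \S\ref{open}.

\section{Preliminaries on universal traces.}

\subsection{Notation.}\label{not} Let $S$ be a domain of finite type over $\Z$ or over a complete Noetherian local ring. Its canonical module $\omega_S$ is the lowest nonzero cohomology module of the dualizing complex induced from the base. It is finite and torsion-free of rank one, and it is free at the regular primes. For a finite extension of domains $S\subset S'$ we have $\omega_{S'}=\Hom_S(S',\omega_S)$, and the trace $\Tr:\omega_{S'}\to\omega_S$ is evaluation at $1$.

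For an $S$-algebra $B$, put
\[
\ft_B(S)=\{\phi(1)\mid \phi\in\Hom_S(B,\omega_S)\}\subset\omega_S .
\]
This submodule is nonzero as soon as some $\phi$ is nonzero, since $\phi$ may be replaced by $\phi(b\,\cdot)$. We write $\ft(S)=\ft_{S^+}(S)$ and call its elements \emph{universal traces}.

\subsubsection{Cautionary examples}
(1) Countability does not turn purity into splitting. The henselization $V$ of $\Z_{(p)}$ is countable and faithfully flat over $\Z_{(p)}$. The inclusion does not split, because $V/\Z_{(p)}$ is divisible and nonzero while $V$ is $p$-adically separated.

(2) Splittings at the different primes need not glue. Let $M\subset\Q$ be generated by the $1/p$, for all primes $p$. Each $M_{(p)}$ is free over $\Z_{(p)}$, but $\Ext^1(M,\Z)=(\prod_p\F_p)/\Z$ is nonzero.

\subsection{Local duality.} Let $(A,\m)$ be a complete Noetherian local ring of dimension $d$, and let $(\;)^\vee$ denote Matlis duality. We take $\omega_A=H^d_\m(A)^\vee$ and define $\ft_B(A)$ as above, even if $A$ is not a domain. For any $A$-module $M$ we have $H^d_\m(M)=M\otimes H^d_\m(A)$, and hence
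\begin{equation}\label{dual}
\Hom_A(M,\omega_A)=H^d_\m(M)^\vee .
\end{equation}
For an $A$-algebra $B$ it follows that
\begin{equation}\label{perp}
\ft_B(A)=\ker\bigl(H^d_\m(A)\to H^d_\m(B)\bigr)^\perp .
\end{equation}

Let $x\in\m$ be a nonzerodivisor. The dual of the connecting map $H^{d-1}_\m(A/x)\to H^d_\m(A)$ is the adjunction map
\[
\rho:\omega_A\to\omega_{A/x},\qquad \ker\rho=x\omega_A .
\]
The next lemma is the mechanism behind the restriction theorems of \cite{MS,MSTWW}.

\begin{lemma}\label{lift}
Let $B$ be an $A$-algebra on which $x$ is a nonzerodivisor, with $H^{d-1}_\m(B)=0$. Then $\rho(\ft_B(A))=\ft_{B/x}(A/x)$.
\end{lemma}

\begin{proof}
The connecting map $H^{d-1}_\m(B/x)\to H^d_\m(B)$ is injective. By \eqref{dual}, its dual is a surjection
\[
\Hom_A(B,\omega_A)\to\Hom_{A/x}(B/x,\omega_{A/x}).
\]
The connecting maps for $A$ and $B$ are compatible, so evaluation at $1$ carries this surjection to $\rho$.
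\end{proof}

\subsection{Cohomology of absolute integral closures.} For an integral scheme $Y$, let $Y^+$ be its normalization in an algebraic closure of its function field.

\begin{thm}[Hochster--Huneke, Bhatt]\label{CM}
\leavevmode
\begin{enumerate}
\item Let $(A,\m)$ be a complete Noetherian local domain of dimension $d$ and residue characteristic $p>0$. Then $H^i_\m(A^+)$ is zero for $i<d$ and nonzero for $i=d$.
\item Let $S$ be a Noetherian domain of characteristic zero, and let $Y\to\Spec S$ be proper and birational, with $Y$ integral. Then $S^+/p\to R\Gamma(Y^+,\cO/p)$ is an isomorphism for every prime $p$.
\end{enumerate}
\end{thm}

In characteristic $p$, part (1) is the main theorem of \cite{HH}. In mixed characteristic, \cite[Theorem 1.1]{B2} says that $A^+/p$ is Cohen--Macaulay over $A/p$. Part (1) then follows from the long exact sequence for multiplication by $p$, since $H^i_\m(A^+)$ is $p$-power torsion. Part (2) is \cite[Theorem 3.1]{B2}, after passing to the limit over the finite covers of $Y$.

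\section{Algebras of finite type over a complete local ring.}

\subsection{The complete local case.} The following proposition is essentially due to Ma, Schwede, Tucker, Waldron and Witaszek \cite{MSTWW}. We give the proof, which follows their induction.

\begin{prop}\label{local}
Let $A$ be a complete Noetherian local domain of residue characteristic $p>0$, and let $Q$ be a prime with $A_Q$ regular. Then $\ft(A)_Q=(\omega_A)_Q$. Consequently there is an $A$-linear map $\Phi:A^+\to A$ with $\Phi(1)\notin Q$.
\end{prop}

\begin{proof}
We use induction on the height of $Q$. If $Q=0$, the claim is that $\ft(A)\neq0$. This follows from \eqref{dual} and Theorem \ref{CM}(1).

Otherwise choose $x\in Q$ that is part of a regular system of parameters of $A_Q$. The prime $P=xA_Q\cap A$ has height one. Thus $D=A/P$ is a complete local domain with $\dim D=\dim A/x$, and $D_Q=(A/x)_Q$ is regular of dimension $\dim A_Q-1$. By \eqref{dual},
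\[
\omega_D=\Hom_A(D,\omega_{A/x})\subset\omega_{A/x},
\]
with equality after localizing at $Q$.

The quotient of $A^+$ by a prime over $P$ is a copy of $D^+$. A linear map $D^+\to\omega_D$ therefore gives a linear map $A^+/x\to\omega_{A/x}$ with the same value at $1$. By Lemma \ref{lift} and Theorem \ref{CM}(1),
\[
\ft(D)\subset\ft_{A^+/x}(A/x)=\rho(\ft(A)).
\]
The induction hypothesis for $D$ now gives $\rho(\ft(A))_Q=(\omega_{A/x})_Q$. Hence $(\omega_A)_Q=\ft(A)_Q+x(\omega_A)_Q$, and Nakayama's lemma proves the first assertion. For the second, compose with a linear map $\omega_A\to A$ that is an isomorphism at $Q$.
\end{proof}

\subsection{Extracting a coefficient.} To remove the completion we pass to a cone, a device used for test ideals in \cite{HLS} and \cite[Appendix]{DM2}.

\begin{prop}\label{cone}
Let $S$ be a domain of finite type over a complete Noetherian local ring $\Lambda$ of residue characteristic $p>0$. Let $Q$ be a prime with $S_Q$ regular. Then there is an $S$-linear map $\phi:S^+\to S$ with $\phi(1)\notin Q$.
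\end{prop}

\begin{proof}
We may assume that $\Lambda\subset S=\Lambda[s_1,\dots,s_n]$. Consider the graded ring
\[
\Sigma=\Lambda[u,s_1u,\dots,s_nu]\subset S[u].
\]
Its $\Sigma_{>0}$-adic completion $A=\prod_k\Sigma_k$ is a quotient of a power series ring over $\Lambda$ and a subring of $S[[u]]$. So $A$ is a complete Noetherian local domain, and it is flat over $\Sigma$.

Let $\mathfrak Q=\Sigma\cap QS[u]$. Since $\Sigma[1/u]=S[u,1/u]$, the ring $\Sigma_{\mathfrak Q}=S[u]_{QS[u]}$ is regular. The quotient $A/\mathfrak QA$ is the completion of $\Sigma/\mathfrak Q$, and so embeds in $(S/Q)[[u]]$. Thus $\mathfrak QA$ is prime, and it consists of the series in $A$ whose coefficients all lie in $Q$. The map $\Sigma_{\mathfrak Q}\to A_{\mathfrak QA}$ is flat and local, and its closed fibre is a field. Hence $A_{\mathfrak QA}$ is regular.

By Proposition \ref{local}, there are an $A$-linear map $\Phi:A^+\to A$ and an index $j$ such that the coefficient of $u^j$ in $\Phi(1)$ is not in $Q$. Embed $S^+[u]$ in the fraction field of $A^+$, compatibly with $\Sigma\subset A$. For $b\in S^+$, the element $u^kb$ is integral over $\Sigma$ for all large $k$. Define
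\[
\phi(b)=\text{the coefficient of $u^{j+k}$ in }\Phi(u^kb)\in S[[u]].
\]
This does not depend on $k$, because $u\in A$. The map $\phi$ is $\Lambda$-linear. The equality $\Phi(u^{k+1}s_ib)=s_iu\,\Phi(u^kb)$ gives $\phi(s_ib)=s_i\phi(b)$. So $\phi$ is $S$-linear, and $\phi(1)\notin Q$.
\end{proof}

\section{Test modules, one prime at a time.}

From now on, an \emph{arithmetic domain} is a normal domain that is finitely generated and flat over $\Z$. Such a ring $S$ is excellent and Jacobson. Each of its maximal ideals contains a prime number, and only finitely many prime numbers are invertible in it. Its normalization in a finite extension of the fraction field is again an arithmetic domain, finite over $S$. We write $\widehat M_\m$ for the completion of a finite module $M$ at a maximal ideal $\m$.

\subsection{The upper bound.}\label{J} Choose a projective birational morphism $Y\to\Spec S$ with $Y$ normal and $Y_\Q$ smooth, and put
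\[
J=H^0(Y,\omega_Y)\subset\omega_S .
\]
Then $J_\Q$ is the Grauert--Riemenschneider module of $S_\Q$, which does not depend on $Y$. The next lemma is a form of the comparison between finite covers and alterations in \cite[Corollary 4.13]{BM1}.

\begin{lemma}\label{upper}
Let $\m$ be a maximal ideal of $S$. Then
\[
\bigcap_{S'}\widehat{(\Tr\,\omega_{S'})}_\m\subset\widehat J_\m ,
\]
where $S'$ runs over the normal finite extensions of $S$ in $S^+$. In particular $\ft(S)\subset J$.
\end{lemma}

\begin{proof}
Let $d$ be the height of $\m$, and $p$ its residue characteristic. By local duality, the left side is the orthogonal of the kernel of $H^d_\m(S)\to H^d_\m(S^+)$. By Grothendieck duality and local duality, the right side is the orthogonal of the kernel of $H^d_\m(S)\to H^d_\m(R\Gamma(Y,\cO))$.

Theorem \ref{CM}(2) shows that $p$ is invertible on the cone of $S^+\to R\Gamma(Y^+,\cO)$. This cone therefore has no local cohomology at $\m$, so
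\[
H^d_\m(S^+)=H^d_\m(R\Gamma(Y^+,\cO)).
\]
Hence the first kernel contains the second. Finally, $\ft(S)$ lies in every $\Tr\,\omega_{S'}$, and an inclusion of submodules of $\omega_S$ can be checked after completing at the maximal ideals.
\end{proof}

\subsection{The test module at $p$.}\label{taup} Recall that an algebra $B$ over a local ring $(A,\m)$ is \emph{big Cohen--Macaulay} if $\m B\neq B$ and every system of parameters of $A$ is a regular sequence on $B$. If $A$ is regular, such an algebra is faithfully flat.

\begin{thm}[{\cite[Theorem B (1), (3), (10)]{BM2}}]\label{BM}
For every arithmetic domain $S$ and every prime $p$ not invertible in $S$, there is an $S_{(p)}$-submodule $\tau_p(S)\subset(\omega_S)_{(p)}$ with the following properties.
\begin{enumerate}
\item $\tau_p(S)[1/p]=J_\Q$.
\item If $S\subset S'$ is a finite extension of arithmetic domains, then $\Tr(\tau_p(S'))=\tau_p(S)$.
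\item If $\m$ is a maximal ideal containing $p$ and $A=\widehat S_\m$, then $\tau_p(S)\otimes A=\ft_B(A)$ for some big Cohen--Macaulay $A$-algebra $B$.
\end{enumerate}
\end{thm}

This is the module $\tau(\omega_X)=\tau(\cO_X,-K_X)$ of \cite{BM2}, for $X=\Spec S_{(p)}$ over $\Z_{(p)}$. In (3), any sufficiently large perfectoid big Cohen--Macaulay $A^+$-algebra will do. By \eqref{perp}, $\ft_B(A)$ is the module denoted $\tau_B(\omega_A)$ in \cite{MS}.

\subsection{Large primes.} Let $\bar S$ be a normal ring of finite type over $\F_p$. Its \emph{parameter test module} $\tau(\omega_{\bar S})\subset\omega_{\bar S}$ is described as follows. Let $(\bar A,\m)$ be the completion of $\bar S$ at a maximal ideal, and let $F$ denote the action of Frobenius on local cohomology. Then $\tau(\omega_{\bar S})\otimes\bar A$ is the orthogonal of
\[
0^*=\{\eta\in H^{\dim\bar A}_\m(\bar A)\mid\text{for some }c\ne0\text{ in }\bar A,\ cF^e(\eta)=0\text{ for all }e\ge0\}.
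\]

\begin{thm}[Hara, Smith, Takagi]\label{Hara}
Let $S$ and $J$ be as in \S\ref{J}. For all sufficiently large $p$, the ring $S/p$ is normal and the image of $J$ in $\omega_{S/p}$ is $\tau(\omega_{S/p})$.
\end{thm}

This is the theorem that multiplier ideals reduce to test ideals, applied to the pair $(\Spec S_\Q,-K)$ for an anti-effective canonical divisor $K$. See \cite{Ha,Sm,Ta}, and \cite[Theorem 1]{FDTT} for the global formulation.

\begin{prop}\label{large}
For all sufficiently large $p$, we have $\tau_p(S)=J_{(p)}$.
\end{prop}

\begin{proof}
Take $p$ so large that it is not invertible in $S$, that Theorem \ref{Hara} applies, and that the finite $S$-module $\omega_S/J$ has no $p$-torsion. By Theorem \ref{BM}(1), we then have $\tau_p(S)\subset J_{(p)}$, and the quotient is killed by a power of $p$. It suffices to prove equality after completing at a maximal ideal $\m$ containing $p$.

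Let $A$ and $B$ be as in Theorem \ref{BM}(3). Put $d=\dim A$, $\bar A=A/p$ and $\bar B=B/p$. Then $\bar A$ is a normal domain and $\bar B$ is a big Cohen--Macaulay $\bar A$-algebra. We claim that
\begin{equation}\label{tight}
\ker\bigl(H^{d-1}_\m(\bar A)\to H^{d-1}_\m(\bar B)\bigr)\subset0^* .
\end{equation}
The argument is Hochster's \cite{Ho2}. The module $H^{d-1}_\m(\bar B)$ is nonzero, and $\omega_{\bar A}$ embeds in $\bar A$. So \eqref{dual} gives a linear map $\psi:\bar B\to\bar A$ with $c=\psi(1)\ne0$. If $\eta$ lies in the kernel, so does each $F^e(\eta)$. Applying $\psi$ gives $cF^e(\eta)=0$, which proves the claim.

Take orthogonals in \eqref{tight}. Theorem \ref{Hara} and Lemma \ref{lift} give
\[
\rho(\widehat J_\m)=(0^*)^\perp\subset\ft_{\bar B}(\bar A)=\rho(\ft_B(A)).
\]
Thus $\widehat J_\m\subset\ft_B(A)+p\,\omega_A$. We know that $\ft_B(A)\subset\widehat J_\m$ and that $\omega_A/\widehat J_\m$ has no $p$-torsion. Therefore $\widehat J_\m=\ft_B(A)+p\widehat J_\m$, and Nakayama's lemma finishes the proof.
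\end{proof}

The bound on $p$ depends on $S$, and no uniformity in a tower of extensions will be needed.

\section{The direct summand theorem over $\Z$.}

\subsection{Gluing the primes.}\label{glue} For an arithmetic domain $S$, define
\[
\tau(S)=\{w\in\omega_S\mid w\in\tau_p(S)\text{ for every prime $p$ not invertible in }S\}.
\]

\begin{lemma}\label{loc}
If $p$ is not invertible in $S$, then $\tau(S)_{(p)}=\tau_p(S)$.
\end{lemma}

\begin{proof}
The inclusion $\subset$ holds by definition. Let $w\in\tau_p(S)$. After multiplying by an integer prime to $p$, we may assume $w\in\omega_S$. By Theorem \ref{BM}(1), we have $nw\in J$ for some integer $n\ge1$. By Proposition \ref{large}, it follows that $w\in J_{(\ell)}=\tau_\ell(S)$ for almost all primes $\ell$.

Let $\ell\ne p$ be one of the finitely many remaining primes not invertible in $S$. Since $w\in J_\Q=\tau_\ell(S)[1/\ell]$, some power of $\ell$ multiplies $w$ into $\tau_\ell(S)$. The product of these powers is prime to $p$ and multiplies $w$ into $\tau(S)$.
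\end{proof}

\begin{thm}\label{T3}
Let $S$ be an arithmetic domain, and let $J$ be as in \S\ref{J}.
\begin{enumerate}
\item We have $\tau(S)\subset\ft(S)\subset J$.
\item These three modules become equal after inverting some integer $N\ge1$.
\item If $S_Q$ is regular, then $\ft(S)_Q=(\omega_S)_Q$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The second inclusion is Lemma \ref{upper}. For the first, let $S\subset S'$ be a finite extension of arithmetic domains. A prime number is invertible in $S$ exactly when it is invertible in $S'$. By Lemma \ref{loc} and Theorem \ref{BM}(2), the submodules $\Tr(\tau(S'))$ and $\tau(S)$ of $\omega_S$ agree at every maximal ideal. Hence
\begin{equation}\label{surj}
\Tr(\tau(S'))=\tau(S).
\end{equation}

The ring $S^+$ is countable, so it is the union of a chain $S=S_0\subset S_1\subset\cdots$ of normal finite extensions. Let $w_0\in\tau(S)$. By \eqref{surj}, applied to each step of the chain, we can choose successively $w_i\in\tau(S_i)$ with $\Tr(w_{i+1})=w_i$. Under the identifications $\omega_{S_i}=\Hom_S(S_i,\omega_S)$, the traces are the restriction maps. The $w_i$ therefore define a linear map $\phi:S^+\to\omega_S$ with $\phi(1)=w_0$.

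(2) This follows from (1), Lemma \ref{loc} and Proposition \ref{large}.

(3) The ring $S$ is Jacobson and its regular locus is open, so $Q$ lies in a maximal ideal $\m$ with $S_\m$ regular. The algebra $B$ of Theorem \ref{BM}(3) is then faithfully flat over $A=\widehat S_\m$. By \eqref{perp}, $\ft_B(A)=\omega_A$. Hence $\tau(S)_\m=(\omega_S)_\m$, and we conclude by (1).
\end{proof}

\subsection{Proof of Theorem \ref{T1}.} (1) The absolute integral closure commutes with localization, and linear maps localize. We may therefore assume that $S$ is of finite type over the base. If the base is complete local of positive residue characteristic, Proposition \ref{cone} applies. This includes the finitely generated $\F_p$-algebras.

In the remaining cases, let $S'$ be the normalization of $S$. It is finite over $S$, with $S'_Q=S_Q$ and $S'^+=S^+$.

If $S$ contains $\Q$, the normalized field traces define a retraction $S^+\to S'$. Multiply it by an element of the conductor that is not in $Q$.

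Otherwise $S'$ is an arithmetic domain. By Theorem \ref{T3}(3), some linear map $S^+\to\omega_{S'}$ sends $1$ to a generator of $(\omega_{S'})_Q\cong S_Q$. Compose it with an $S$-linear map $\omega_{S'}\to S$ that is an isomorphism at $Q$.

\smallskip
(2) The values $\phi(1)$ form an ideal of $S$. By (1) it lies in no prime, so some $\phi$ satisfies $\phi(1)=1$. Let $S\to T$ be injective and integral. The quotient of $T$ by a prime lying over $0$ embeds in $S^+$. The composite $T\to S^+\xrightarrow{\phi}S$ is a retraction. \qed

\subsection{Multiplier ideals.} Theorem \ref{T2}(1) follows from Theorem \ref{T3}(2). We now prove Theorem \ref{T2}(2).

Let $S$ be a $\Q$-Gorenstein arithmetic domain with fraction field $E$. Write $\omega_S=S(K)\subset E$, with $rK$ Cartier. Adjoin $r$-th roots of finitely many local equations of $rK$, and normalize. This gives a finite extension $S'$, with fraction field $E'$, on which $K$ pulls back to a Cartier divisor $K'$. Let $I=S'(-K')$, an invertible fractional ideal.

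The submodules $\Hom_S(S',S)$ and $I\omega_{S'}$ of $\Hom_E(E',E)$ are reflexive over $S$, and they agree over the regular locus of $S$. So they are equal. By adjunction,
\[
\Hom_S(S^+,S)=\Hom_{S'}(S^+,I\omega_{S'})=I\otimes_{S'}\Hom_{S'}(S^+,\omega_{S'}).
\]
The ideal of values $\phi(1)$ is therefore $\Tr(I\,\ft(S'))$. Let $\pi:Y'\to\Spec S'_\Q$ be a resolution. By Theorem \ref{T3}(2),
\[
\Tr(I\,\ft(S'))_\Q=\Tr\,H^0\bigl(Y',\omega_{Y'}(-\pi^*K')\bigr).
\]
The right side is the multiplier ideal of $S_\Q$, by the transformation rule for multiplier ideals under alterations \cite[\S8]{BST}. \qed

\begin{cor}
Let $S$ be a $\Q$-Gorenstein arithmetic domain. Then $S_\Q$ is log terminal if and only if, for some $N\geq1$, the ring $S[1/N]$ is a direct summand of each of its integral extensions.
\end{cor}

\begin{proof}
If the multiplier ideal is trivial, some $\phi:S^+\to S$ sends $1$ to an integer $N\geq1$, and $\phi/N$ is a retraction over $S[1/N]$. For the converse, apply Theorem \ref{T2}(2) to $S[1/N]$.
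\end{proof}

\subsection{Freeness.} We prove Theorem \ref{T2}(3). Let $R$ be a regular arithmetic domain, and write $R^+$ as the union of a chain of normal finite extensions $S_i$.

\smallskip
(a) Suppose $\dim R\le2$. Each $S_i$ is Cohen--Macaulay, hence projective over $R$, and its singular locus is a finite set of closed points. By Theorem \ref{T3}(3), the module $\omega_{S_i}/\ft(S_i)$ has finite length. The images of the $\omega_{S_j}$ in $\omega_{S_i}$ all contain $\ft(S_i)$, so they stabilize as $j$ grows.

We finish with the argument of Raynaud and Gruson \cite{RG}. For every $R$-module $M$, the inverse system
\[
\Hom_R(S_i,M)=\omega_{S_i}\otimes_R\omega_R^{-1}\otimes_RM
\]
satisfies the Mittag-Leffler condition, by right exactness of the tensor product. Since the $S_i$ are projective,
\[
\Ext^1_R(R^+,M)={\varprojlim_i}^1\Hom_R(S_i,M)=0.
\]
Thus $R^+$ is projective. It is not finitely generated, so it is free by Bass's theorem \cite{Ba}.

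\smallskip
(b) Suppose that $R^+$ is a direct summand of a free module $G$. We claim that $\ft(S)_\Q=(\omega_S)_\Q$ for every normal finite extension $S\subset R^+$ of $R$.

Let $w\in\omega_S=\Hom_R(S,\omega_R)$. Using normalized traces, extend $w$ to a linear map $R^+\to(\omega_R)_\Q$, and then to $G$. The submodule $S$ lies in the span of finitely many basis vectors of $G$. Change the extension to zero on all the other basis vectors, and clear denominators. We obtain a map $R^+\to\omega_R$ extending $nw$, for some $n\geq1$. Since $\Hom_R(R^+,\omega_R)=\Hom_S(S^+,\omega_S)$, this proves the claim.

By Theorem \ref{T3}(1), we then have $J_\Q=(\omega_S)_\Q$ for every such $S$. If $\dim R\geq3$, this is false. Indeed, $R_\Q$ then has a prime $\mathfrak q$ of height two, with regular parameters $x,y\in R$. The ring
\[
R_{\mathfrak q}[z]/(z^3-x^3-y^3)
\]
is a normal local surface singularity, whose tangent cone is the cone over a smooth plane cubic. Blowing up its maximal ideal $\mathfrak n$ resolves it, with discrepancy $-1$. Its Grauert--Riemenschneider module is therefore $\mathfrak n\omega\neq\omega$. This ring is a localization of the normalization $S$ of $R[z]/(z^3-x^3-y^3)$, so $J_\Q\neq(\omega_S)_\Q$. \qed

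\section{A local-global principle for projective schemes.}

\subsection{Statement.}\label{B} Let $X$ be a normal integral scheme, projective and flat over $\Z$, and let $L$ be an ample line bundle. Write $X^+$ as the limit of a tower of normal finite covers $X_i$, with $X_0=X$. We omit pullbacks and finite pushforwards from the notation. The groups
\[
M_i=H^0(X_i,\omega_{X_i}\otimes L)=\Hom_X(\cO_{X_i},\omega_X\otimes L)
\]
are free of finite rank over $\Z$. Under the traces they form an inverse system, with limit $\Hom_X(\cO_{X^+},\omega_X\otimes L)$. Let $B_i\subset M_i$ be the image of this limit, and put
\[
B_{i,p}=\bigcap_{j\geq i}\Tr(M_j\otimes\Z_p)\subset M_i\otimes\Z_p .
\]
Intersections of this kind are the spaces of $+$-stable sections studied in \cite{BM1}.

\begin{thm}\label{T4}
For every prime $p$ we have $B_0\otimes\Z_p=B_{0,p}$. Consequently
\[
B_0=\bigcap_{j}\Tr(M_j).
\]
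\end{thm}

\begin{proof}
For each $i$, choose a projective birational morphism $Y_i\to X_i$ with $Y_i$ normal and $(Y_i)_\Q$ smooth. Let $\cJ_i\subset\omega_{X_i}$ be the direct image of $\omega_{Y_i}$, and put $N_i=H^0(X_i,\cJ_i\otimes L)\subset M_i$.

\smallskip
(a) \emph{We have $N_i\subset B_i\otimes\Q$.} It suffices to treat $i=0$. The section ring $\Sigma=\bigoplus_{k\geq0}H^0(X,L^k)$ is an arithmetic domain. The complement $U$ of $V(\Sigma_{>0})$ in $\Spec\Sigma$ is a $\mathbf G_m$-torsor $q:U\to X$. The invariant form on its fibres gives
\[
q_*\omega_U=\bigoplus_{k\in\Z}\omega_X\otimes L^k .
\]
The relative spectrum $W$ of $\bigoplus_{k\geq0}L^k$ over $(Y_0)_\Q$ is a resolution of $\Spec\Sigma_\Q$. In the same grading,
\[
H^0(W,\omega_W)=\bigoplus_{k\geq1}H^0(X,\cJ_0\otimes L^k)\otimes\Q .
\]
Let $w\in N_0$, viewed in degree one. By Theorem \ref{T3}(2), there is a linear map $\Sigma^+\to\omega_\Sigma$ sending $1$ to $nw$, for some $n\geq1$. Restrict it to $U$, and choose a morphism $U^+\to X^+$ over $q$. The composite
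\[
\cO_{X^+}\to q_*\cO_{U^+}\to q_*\omega_U\to\omega_X\otimes L
\]
sends $1$ to $nw$. Thus $nw\in B_0$.

\smallskip
(b) \emph{We have $B_{i,p}\subset N_i\otimes\Z_p$.} By properness, the closed points of $X_i\otimes\Z_p$ are the closed points of $X_i$ of residue characteristic $p$, and the completed local rings are the same. By Lemma \ref{upper}, an element of $B_{i,p}$ lies in the completed stalk of $\cJ_i\otimes L$ at each of these points. It is therefore a section of that sheaf over $X_i\otimes\Z_p$.

\smallskip
(c) Put $M'_i=M_i\cap(B_i\otimes\Q)$. Since $\Tr(B_{i+1})=B_i$, the $M'_i$ form an inverse subsystem containing the $B_i$. The images of the $M'_j$ in $M'_i$ all contain the subgroup $B_i$, which has finite index. So this subsystem satisfies the Mittag-Leffler condition. Its stable images are the images of its limit, namely the $B_i$. Choose $j$ with $\Tr(M'_j)=B_0$.

By compactness, $B_{i,p}$ is the image of $\varprojlim_k(M_k\otimes\Z_p)$, so $\Tr(B_{j,p})=B_{0,p}$. By (a) and (b), we have $B_{j,p}\subset M'_j\otimes\Z_p$. Hence $B_{0,p}\subset B_0\otimes\Z_p$. The reverse inclusion holds by definition.

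Finally, an element of $\bigcap_j\Tr(M_j)$ lies in $B_{0,p}=B_0\otimes\Z_p$ for every $p$. It therefore lies in $B_0$.
\end{proof}

\begin{cor}
Suppose that $\omega_X$ is invertible and $\omega_X^{-1}$ is ample. If $\cO_X\to\cO_{X'}$ splits for every finite surjective morphism $X'\to X$, then $\cO_X\to\cO_{X^+}$ splits.
\end{cor}

\begin{proof}
Apply the theorem to $L=\omega_X^{-1}$ and the section $1$.
\end{proof}

\subsection{Open questions.}\label{open} In the affine case, Theorem \ref{T3} gives only bounds for $\ft(S)$ at the singular points lying over the primes that divide $N$.

\begin{qn}
Let $S$ be a finitely generated domain that is a direct summand of each of its finite extensions. Is it a direct summand of $S^+$?
\end{qn}

Our arguments use either countability or a complete base. The examples of \cite{DM1} show that some hypothesis is needed in characteristic $p$.

\begin{qn}
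Is there an excellent regular domain $R$ of characteristic zero for which $R\subset R^+$ does not split?
\end{qn}

\section*{Index of symbols}

\noindent $\omega_S,\ \Tr,\ \ft_B(S),\ \ft(S)$ \dotfill \ref{not}

\noindent $J$ \dotfill \ref{J}

\noindent $\tau_p(S)$ \dotfill \ref{taup}

\noindent $\tau(S)$ \dotfill \ref{glue}

\noindent $M_i,\ B_i,\ B_{i,p}$ \dotfill \ref{B}

\end{document}
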